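# There are no lattice translation surfaces of finite area and infinite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-area translation surface whose Veech group contains a lattice is a compact surface with finitely many punctures. This settles a question of Treviño. More generally, no family of finite-area surfaces of infinite type carries an $SL(2,\mathbb R)$-invariant probability measure. Both results follow from one inequality, valid for every finite-area surface and uniform in the genus. We also construct a finite-area surface of infinite genus whose Veech group is of the first kind. Finally, we show that the Kerckhoff–Masur–Smillie theorem fails in finite area: up to a null set, the ergodic directions can form any measurable set.

## 1. Introduction

A *translation surface* $S$ is a connected surface without boundary, with an atlas whose transition maps are translations. Cone points are deleted, and we assume nothing about the metric completion. We say that $S$ has *finite type* if it is obtained from a compact Riemann surface $X$ with a nonzero holomorphic 1-form by deleting a finite set $\Sigma$ containing the zeros. In that case put
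$$N(S)=2\,\mathrm{genus}(X)-2+|\Sigma|,$$
the total cone angle divided by $2\pi$. Otherwise $S$ has *infinite type* and $N(S)=\infty$.

The group $G=SL(2,\mathbb R)$ acts by post-composition with charts, so $S$ and $gS$ have the same points and the same area measure. The *Veech group* is $\Gamma(S)=\{g:gS\cong S\}$. Let $a_t=\mathrm{diag}(e^t,e^{-t})$, let $k_\theta$ be the rotation by $\theta$, and let $\oint d\theta$ denote the average over $[0,2\pi]$.

### What was known

Three results are basic to the finite-type theory:

- lattice surfaces exist and satisfy the Veech dichotomy [V3];
- moduli spaces carry finite $G$-invariant measures [Ma, V2];
- on every surface the flow is ergodic in almost every direction [KMS].

Treviño [T] proved that on any finite-area surface the flow is ergodic if its Teichmüller orbit does not diverge in $G/\Gamma(S)$. He asked whether a finite-area surface of infinite genus can have a Veech group of the first kind, whether that group can be a lattice, and whether the Veech dichotomy would then hold.

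The lattice problem was restated in [HT], and the November 2026 version of [ARSVW] lists it as open. The closest known examples have non-elementary Veech groups [Ch, H2], including free groups of every finite rank [ARSVW].

In *infinite* area there are lattice surfaces [H1, PSV], and there are surfaces that are non-ergodic in almost every direction [FU]. I know of no earlier finite-area example of the latter kind whose flows are defined almost everywhere.

### Results

**Theorem A.** *A translation surface of finite area whose Veech group contains a lattice has finite type.*

In particular, by [V3], every finite-area lattice surface satisfies the Veech dichotomy.

Theorem A comes from an estimate that involves no Veech group. Let $\mathrm{inj}_S(x)$ be the radius of the largest embedded Euclidean disc centred at $x$. Put
$$K_\rho(S)=\{x:\mathrm{inj}_S(x)\ge\rho\},\qquad A_\rho(S)=\mathrm{area}\,K_\rho(S).$$

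**Theorem B.** *There is an absolute constant $C$ such that, for every translation surface $S$ of area one and every $\rho>0$,*
$$\limsup_{T\to\infty}\frac1T\int_0^T\!\oint A_\rho(a_tk_\theta S)\,d\theta\,dt\le\frac{C}{N(S)\,\rho^4}.$$
*In particular, the left side is zero if $S$ has infinite type.*

The lack of a good moduli space is a recognized obstacle in this subject [T, HT, ARSVW]. The next statement shows that no such space, however it is defined, can carry an analogue of the Masur–Veech probability measure. Let $P\subset G$ be the upper triangular subgroup with positive diagonal.

**Corollary C.** *Let $P$ act measurably on a probability space $(Z,\mu)$, preserving $\mu$. Let $(S_z)_{z\in Z}$ be area-one translation surfaces with $S_{pz}\cong pS_z$, such that $N(S_z)$ and all $A_\rho(S_z)$ are measurable in $z$. Then almost every $S_z$ has finite type. If $N(S_z)=N$ almost everywhere, then*
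$$\int A_\rho(S_z)\,d\mu\le \frac{C}{N\rho^4}.$$

The last estimate also applies to compact surfaces. For *every* $G$-invariant probability measure on *every* stratum, it shows that the largest embedded disc has expected radius $O(N^{-1/6})$. For the Masur–Veech measure of a whole stratum, a stronger bound in terms of the genus is proved in [MRR].

The remaining part of Treviño's question has a positive answer.

**Theorem D.** *There is a translation surface of finite area and infinite genus whose Veech group is a Fuchsian group of the first kind.*

The theorem of [KMS] fails in finite area.

**Theorem E.** *Let $\mathcal E\subset[0,\pi)$ be measurable. There is a connected double cover of the square torus, of infinite genus and branched over a convergent sequence of points, whose flow is ergodic for almost every direction in $\mathcal E$ and non-ergodic for almost every direction outside $\mathcal E$.*

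On these covers, all but countably many trajectories in each direction are defined for all time. Taking $\mathcal E=\emptyset$ gives a surface that is non-ergodic in almost every direction.

### Method

Consider the minimum of the Dirichlet energy on $gS$ plus a fixed convex functional. We show that it is a subharmonic function of $g$ on the Teichmüller disc. We choose the functional so that embedded discs force a definite amount of strict subharmonicity. The total amount available up to time $T$ is bounded by the electrical resistance between the bulk of $S$ and the $e^{-T}$-neighbourhood of its singularities. That resistance is at most of order $T/N$.

The subharmonicity rests on the identity $\|\partial^+u\|=\|\partial^-u\|$, which underlies the work of Forni [Fo] and Treviño [T]. We combine it with a telescoping of Fourier modes in the manner of Guillemin and Kazhdan [GK]. The statement is similar in spirit to Yamaguchi's variation of Robin constants [Y].

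Section 2 is related to the rotational components of [BV]. Theorem D uses finite versions of the staircase of [HHW]. Theorem E combines Veech's $\mathbb Z/2$ skew products [V1] with the Venetian blind construction of Davies and Falconer [Da, Fa].

## 2. Infinite type implies infinite total angle

In this section $S$ has finite area. The function $\mathrm{inj}_S$ is 1-Lipschitz, and
$$\|g\|^{-1}\,\mathrm{inj}_S\le \mathrm{inj}_{gS}\le\|g\|\,\mathrm{inj}_S. \tag{1}$$
Each $K_\rho(S)$ is compact. Indeed, a maximal $\rho/2$-separated subset of it is finite because the area is finite, and the closed $\rho/2$-balls about these points are compact and cover it.

A *translation map* is a map from an open subset of $\mathbb C$ to $S$ that is a translation in charts. We repeatedly use the *identity principle*: two translation maps on convex domains that agree at one point agree on the intersection of their domains.

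Let $r(x)\ge\mathrm{inj}_S(x)$ be the largest $s$ for which there is a translation map $B(0,s)\to S$ sending $0$ to $x$. We call this map the *maximal disc* at $x$. If $r(x)=\infty$ for some $x$, then $\mathbb C$ covers $S$, so $S$ is a torus. We assume from now on that $r$ is finite.

Let $f:U\to S$ be a translation map with $U$ convex. Call $q\in\partial U$ *singular* if $r(f(w))\le|w-q|$ for all $w\in U$. If $q$ is not singular, then $f$ extends to a disc around $q$, so $r\circ f$ is bounded below near $q$. Thus $q$ is singular exactly when $r(f(w))\to0$ along some sequence $w\to q$.

Every maximal disc has a singular boundary point. Otherwise the local extensions would glue, by the identity principle, to a translation map on a larger disc.

For $0<\beta<\pi/2$ put
$$W(\theta,\beta,R)=\{se^{i\varphi}:0<s<R,\ |\varphi-\theta|<\beta\}.$$
A *singular sector of type* $(\theta,\beta)$ is a translation map on some $W(\theta,\beta,R)$ for which $0$ is singular. Two such maps define the same *germ* if they agree for small $R$.

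**Lemma 1.** *Finitely many distinct germs of the same type are represented, for all small $R$, by injective maps with pairwise disjoint images.*

*Proof.* Let $f_1,f_2$ be two of the maps, possibly equal. Suppose that $f_1(w_n)=f_2(w_n+v_n)$, where $w_n\to0$, $v_n\to0$ and $v_n\neq0$. Fix $w$ in their common domain. By the identity principle, $f_1(w)=f_2(w+v_n)$ for all large $n$. This contradicts the local injectivity of $f_2$ at $w$.

So for small $R$, the equality $f_1(w)=f_2(w')$ forces $w=w'$. It then forces $f_1=f_2$. ∎

**Proposition 2.** *If there are only finitely many germs of each type, then $S$ has finite type.*

*Proof.* We use only axes $\theta$ that are multiples of $10^\circ$. Call a singular sector *wide* if $\beta=75^\circ$ and *narrow* if $\beta=45^\circ$. Choose $R$ so that all wide and narrow germs are represented with radius $R$, and so that the conclusion of Lemma 1 holds for each of these types.

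*Step 1: wide sectors can be continued around their tip.* Let $f$ be wide with axis $\theta$, and let $w=\frac R3e^{i\theta}$. We claim that $s:=r(f(w))$ equals $|w|$.

We know that $s\le|w|$. Let $h:B(w,s)\to S$ be the maximal disc at $f(w)$, and let $q$ be a singular boundary point of it. Then $|q|<R$, and $q$ is not in the domain of $f$.

If $q\ne0$, the triangle $0,w,q$ therefore has angle at least $75^\circ$ at $0$. Since $|w-q|\le|w|$, its angle at $q$ is also at least $75^\circ$. So its angle at $w$ is at most $30^\circ$.

Hence $B(w,s)$ contains a small narrow sector with tip $q$ and axis $\theta$. The map $z\mapsto h(q+z)$ thus defines a narrow germ $f'$, and $f'(w-q)=f(w)$ by the identity principle. The restriction of $f$ is also a narrow germ with axis $\theta$. Our choice of $R$ now gives $w-q=w$. This proves the claim.

The disc $B(w,|w|)$ contains small wide sectors with tip $0$ and axes $\theta\pm10^\circ$. So there are unique wide germs $f^\pm$ with these axes that agree with $f$ on the overlaps.

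*Step 2: the thin part is a finite union of punctured cones.* The maps $f\mapsto f^\pm$ are mutually inverse permutations of the finite set of wide germs. Each cycle glues to a locally translational map $F$ into $S$ from a punctured Euclidean cone of radius $R$, whose angle is a finite multiple of $2\pi$.

Let $z$ be a point of such a cone at distance $|z|<R/2$ from the apex. Then $r(F(z))=|z|$, and the apex is the only singular boundary point of the maximal disc at $F(z)$. So $F(z)$ determines the vector from the apex to $z$.

Two such points with the same image therefore lie in wide sectors with the same axis. They coincide, by the choice of $R$. Thus the punctured cones of radius $R/2$ are disjointly embedded in $S$.

Conversely, let $r(x)<R/2$. At a singular boundary point, the maximal disc at $x$ contains a wide germ whose axis is within $5^\circ$ of the inward normal. By the identity principle, $x$ lies in the corresponding cone, at distance $r(x)$ from the apex. Hence $\{r<R/2\}$ is exactly the union of these punctured cones.

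*Step 3: the rest is relatively compact.* Put $\ell=R/20$. By Step 2, the set $Y=\{r>\ell\}$ is connected.

For $0<|v|<\ell$, moving by the vector $v$ defines a map $Y\to S$ whose fixed set is open and closed. It does not fix a point at distance $3\ell$ from an apex, so it has no fixed point.

Suppose that the disc of radius $\ell/2$ at some $y\in Y$ identified two points differing by $v$. The identity principle, applied in the disc of radius $\ell$, would make $y$ such a fixed point. Therefore $Y\subset K_{\ell/2}(S)$, which is compact. Adding the finitely many apexes to $S$ now gives a compact surface, to which $dz$ extends holomorphically. ∎

**Corollary 3.** *Let $\alpha$ be a real number with $0<\alpha\le N(S)$. Then $S$ contains finitely many disjointly embedded singular sectors whose angles sum to more than $\alpha$.*

*Proof.* In finite type, cut small punctured cones into sectors. Their total angle is $2\pi N(S)$. In infinite type, apply Proposition 2 and Lemma 1. ∎

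## 3. A mean value inequality for the Dirichlet energy

Let $S$ be non-compact, and let $\Omega\subset S$ be a relatively compact open set with smooth boundary. We work in the space of real functions on $S$
$$H=\mathbb R\oplus H^1_0(\Omega).$$
Its elements are constant outside $\Omega$. Let
$$Q_g(u)=\int_S|(g^{-1})^{\mathsf T}\nabla u|^2$$
be the Dirichlet energy of $u$ on $gS$, and write $Q=Q_I$. By the Poincaré inequality, the $H^1$ norm of $u=c+u_0\in H$ is equivalent to $|c|+Q(u)^{1/2}$.

**Proposition 4.** *Let $\theta\mapsto u_\theta\in H$ be continuous and $2\pi$-periodic. For all $g\in G$ and $t\in\mathbb R$,*
$$Q_g\Big(\oint u_\theta\,d\theta\Big)\le\oint Q_{a_tk_\theta g}(u_\theta)\,d\theta .$$

*Proof.* Replacing $S$ by $gS$, we may assume $g=I$. Put $\partial^\pm=\partial_x\pm i\partial_y$. Integration by parts gives, in $L^2$ norms,
$$\|\partial^+v\|=\|\partial^-v\|\qquad\text{for all } v\in H\otimes\mathbb C. \tag{2}$$
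Write $c=\cosh t$ and $s=\sinh t$. The matrix $a_{-t}$ acts on $\mathbb C$ by $w\mapsto cw-s\bar w$. So for real $u$,
$$Q_{a_tk_\theta}(u)=\|c\,\partial^+u-se^{-2i\theta}\partial^-u\|^2 .$$
Let $\hat u_j=\oint e^{-ij\theta}u_\theta\,d\theta$. By Parseval's identity,
$$\oint Q_{a_tk_\theta}(u_\theta)\,d\theta=\sum_{j\in\mathbb Z}\|c\,\partial^+\hat u_j-s\,\partial^-\hat u_{j+2}\|^2 .$$
For complex numbers $A$ and $B$,
$$|cA-sB|^2=|A|^2-|B|^2+|sA-cB|^2.$$
By (2), the $j$-th term of the sum is therefore at least $\|\partial^+\hat u_j\|^2-\|\partial^+\hat u_{j+2}\|^2$. Keep only the terms $j=0,2,4,\dots$. Since $\|\partial^+\hat u_j\|\to0$, these lower bounds telescope to $\|\partial^+\hat u_0\|^2=Q(\hat u_0)$. ∎

## 4. Proof of Theorem B

There is nothing to prove if $N(S)=0$, so assume that $S$ is non-compact. Fix $\rho>0$, $\eta\in(0,1)$, and a real number $\alpha$ with $0<\alpha\le N(S)$.

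### 4.1 A source near the singularities

By Corollary 3, there are disjointly embedded singular sectors $f_1,\dots,f_n$ of some radius $2R$, and closed arcs $I_j$ inside their angular ranges, with $\sum|I_j|=\alpha$. For $0<\varepsilon\le R$ define a probability measure $\nu_\varepsilon$ by
$$\int u\,d\nu_\varepsilon=2\int_{1/2}^1M_u(\varepsilon\sigma)\,d\sigma,\qquad M_u(s)=\frac1\alpha\sum_j\int_{I_j}u\big(f_j(se^{i\varphi})\big)\,d\varphi .$$
It has bounded density, and its support is a compact subset of $\{r\le\varepsilon\}$.

The sectors are disjointly embedded, so Cauchy–Schwarz in polar coordinates gives
$$|M_u(s')-M_u(s)|\le\big(\alpha^{-1}\log(s'/s)\big)^{1/2}Q(u)^{1/2}\qquad(s<s').$$

Let $\lambda$ be normalized area on a fixed compact set of area at least $1-\eta$. Since $S$ is connected, the supports of $\lambda$ and $\nu_R$ lie in one compact connected subsurface. The Poincaré inequality there gives $|\int u\,d(\nu_R-\lambda)|\le C_1Q(u)^{1/2}$. Consequently, for $u\in H^1(S)$,
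$$\Big|\int u\,d(\nu_\varepsilon-\lambda)\Big|\le\Big(C_1+\big(\alpha^{-1}\log(R/\varepsilon)\big)^{1/2}\Big)Q(u)^{1/2}, \tag{3}$$
with $C_1$ independent of $\varepsilon$.

Now let $T$ be large. Put
$$\varepsilon=\tfrac14\rho e^{-T},\qquad \nu=\nu_\varepsilon,$$
and choose $\Omega\supset K_\varepsilon(S)$ as in Section 3. We record the following fact.

> $(*)$ If $\|g\|\le e^T$ and $x\in K_\rho(gS)$, then the disc of radius $\rho/2$ about $x$ in $gS$ lies in $\Omega$ and misses the support of $\nu$.

Indeed, by (1), the points of that disc satisfy $\mathrm{inj}_S\ge2\varepsilon$.

### 4.2 A convex variational problem

Put
$$\Phi(s)=\sqrt{1+s^2}-1,\qquad \phi(s)=\Phi'(s)=\frac{s}{\sqrt{1+s^2}},\qquad F(s)=\rho^2\Phi(s/\rho^2).$$
The function $F$ is strictly convex, $|F'|<1$, and $F(s)\ge|s|-\rho^2$. For $g\in G$ and $0\le m\le1-\eta$ define
$$J_{g,m}(u)=\tfrac12Q_g(u)+\int_SF(u)-m\int u\,d\nu,\qquad E_m(g)=\min_{u\in H}J_{g,m}(u).$$

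This functional is continuous and strictly convex. It is also coercive, locally uniformly in $g$, because for $u=c+u_0$ we have
$$J_{g,m}(u)\ge\tfrac12Q_g(u)+\eta|c|-O(Q(u)^{1/2})-\rho^2.$$
So it has a unique minimizer $u=u_{g,m}$, which satisfies
$$Q_g(u,\psi)+\int_SF'(u)\psi=m\int\psi\,d\nu\qquad(\psi\in H). \tag{4}$$

Put $\mathcal B_F(s,t)=F(s)-F(t)-F'(t)(s-t)\ge0$. By (4), for every $v\in H$,
$$J_{g,m}(v)=E_m(g)+\tfrac12Q_g(v-u)+\int_S\mathcal B_F(v,u). \tag{5}$$

**Lemma 5.**

1. *The minimizer $u_{g,m}\in H$ is continuous in $(g,m)$. For fixed $g$, the value $u_{g,m}(x)$ is jointly continuous in $m$ and $x\in\Omega$.*
2. *The minimizer is nonnegative and nondecreasing in $m$, and $\int_SF'(u_{g,m})=m$.*
3. *We have $E_m\le0$ on $G$, and $-E_m(I)\le T/\alpha+C_2$, with $C_2$ independent of $T$ and $m$.*

*Proof.* (1) Let $(g_n,m_n)\to(g,m)$, with minimizers $u_n$. They are bounded by coercivity. The functionals converge uniformly on bounded sets, so $J_{g,m}(u_n)\to E_m(g)$. By (5), $Q_g(u_n-u)\to0$. Hence $(u_n)$ is precompact in $H$, and every limit point is the minimizer $u$.

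In $\Omega$ we have $\Delta_gu_{g,m}=F'(u_{g,m})-m\nu$, where $\Delta_g$ is the Laplacian of $gS$. The right side is continuous in $m$ with values in $L^2$. The second assertion follows from interior $H^2$ estimates and the Sobolev embedding.

(2) Let $m<m'$. Subtract the two equations (4) and take $\psi=(u_{g,m}-u_{g,m'})_+\in H$. This gives
$$Q_g(\psi)+\int_S\big(F'(u_{g,m})-F'(u_{g,m'})\big)\psi\le0 .$$
Since $F'$ is strictly increasing, $\psi=0$. Nonnegativity follows because $u_{g,0}=0$. Taking $\psi=1$ in (4) gives the last assertion.

(3) We have $E_m(g)\le J_{g,m}(0)=0$. Let $b$ be the coefficient of $Q(u)^{1/2}$ in (3). Since $m\lambda$ has density at most one, $m\int u\,d\lambda\le\int_S|u|$. Therefore
$$J_{I,m}(u)\ge\tfrac12Q(u)-bQ(u)^{1/2}-\rho^2\ge-\tfrac12b^2-\rho^2 .$$
Finally, $\frac12b^2\le C_1^2+\alpha^{-1}\big(T+\log(4R/\rho)\big)$. ∎

### 4.3 Subharmonicity

Fix $g$, $m$ and $s>0$. Write $u=u_{g,m}$, $u_\theta=u_{a_sk_\theta g,m}$ and $\bar u=\oint u_\theta\,d\theta$. Proposition 4 gives
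$$\oint E_m(a_sk_\theta g)\,d\theta\ge J_{g,m}(\bar u)+\oint\!\!\int_SF(u_\theta)\,d\theta-\int_SF(\bar u).$$
Apply (5) with $v=\bar u$. The terms $F(\bar u)$ cancel, and we obtain
$$\oint E_m(a_sk_\theta g)\,d\theta-E_m(g)\ \ge\ \oint\!\!\int_S\mathcal B_F(u_\theta,u)\,d\theta\ \ge0 . \tag{6}$$
Let $D_m(g)$ denote the left side of (6) for $s=1$.

**Lemma 6.** $\displaystyle\int_0^T\!\oint D_m(a_tk_\theta)\,d\theta\,dt\le T/\alpha+C_2$.

*Proof.* Put $e(t)=\oint E_m(a_tk_\theta)\,d\theta$. Since $E_m(k_\varphi g)=E_m(g)$, we have $\oint E_m(gk_\theta)\,d\theta=e(\log\|g\|)$ for all $g$. Averaging (6) gives
$$e(t_0)\le\oint e\big(\log\|a_sk_\varphi a_{t_0}\|\big)\,d\varphi . \tag{7}$$
The argument of $e$ on the right lies in $[0,t_0+s]$, and equals $t_0+s$ at $\varphi=0$.

Suppose the maximum of $e$ on $[0,t]$ is attained at $t_0<t$. Then (7) with $s=t-t_0$, together with continuity, shows that it is also attained at $t$. So $e$ is nondecreasing.

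It follows that $\oint D_m(a_tk_\theta)\,d\theta\le e(t+1)-e(t)$. The integral in the lemma is therefore at most
$$\int_T^{T+1}e-\int_0^1e\le-e(0)=-E_m(I).$$
Now apply Lemma 5(3). ∎

### 4.4 An embedded disc forces strict subharmonicity

**Lemma 7.** *There is an absolute constant $c_0>0$ with the following property. Suppose that $\|g\|\le e^T$ and that $F'(u_{g,m}(x))\in[\frac14,\frac34]$ for some $x\in K_\rho(gS)$. Then $D_m(g)\ge c_0\rho^4$.*

*Proof.* All constants in this proof are absolute. Let $u$ and $u_\theta$ be as above, with $s=1$. In a chart of $gS$ centred at $x$, put
$$v(w)=\rho^{-2}u(\rho w),\qquad v_\theta(w)=\rho^{-2}u_\theta(\rho w).$$
By $(*)$ and (4), on $B(0,\frac12)$ we have
$$\Delta v=\phi(v),\qquad L_\theta v_\theta=\phi(v_\theta),\qquad\text{where }L_\theta=\mathrm{div}\big(k_\theta^{-1}a_{-2}k_\theta\nabla\,\cdot\,\big).$$
Note that $\oint L_\theta\,d\theta=(\cosh2)\,\Delta$.

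The function $v\ge0$ solves $\Delta v=qv$ with $q=(1+v^2)^{-1/2}\in(0,1]$, and $\phi(v(0))\in[\frac14,\frac34]$. Harnack's inequality [GT, Theorem 8.20] gives
$$0<c_1\le v\le c_2\quad\text{on }B:=B(0,\tfrac14).$$

Fix a nonzero function $\chi\in C_c^\infty(B)$ with $\chi\ge0$. Test both equations against $\chi$ and average over $\theta$. This yields
$$(\cosh2-1)\int\phi(v)\chi=\oint\!\!\int\Big[(v-v_\theta)L_\theta\chi+\big(\phi(v_\theta)-\phi(v)\big)\chi\Big]d\theta .$$
The left side is bounded below by a positive constant, and $\phi$ is 1-Lipschitz. Hence
$$\oint\!\!\int_B|v_\theta-v|\,d\theta\ge c_3>0.$$

For $t\in[c_1,c_2]$ and all real $s$, we have $\mathcal B_\Phi(s,t)\ge c_4\,\omega(|s-t|)$, where $\omega(d)=d^2/(1+d)$. The function $\omega$ is convex and increasing. So Jensen's inequality gives $\oint\int_B\mathcal B_\Phi(v_\theta,v)\,d\theta\ge c_0>0$.

Undoing the scaling multiplies this integral by $\rho^4$. The lemma now follows from (6). ∎

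It remains to show that the hypothesis of Lemma 7 holds for many values of $m$.

**Lemma 8.** *If $\|g\|\le e^T$, then*
$$\int_0^{1-\eta}D_m(g)\,dm\ge c_0\rho^4\big(\tfrac12A_\rho(gS)-\eta\big).$$

*Proof.* Write $K=K_\rho(gS)$, $A=A_\rho(gS)$ and $h_m=F'(u_{g,m})$. By Lemma 5, $h_m$ takes values in $[0,1)$, is nondecreasing in $m$, and has integral $m$.

Let $\mathcal I$ be the set of $m$ for which $h_m(K)$ meets $[\frac14,\frac34]$. It is closed, by Lemma 5(1) and the compactness of $K$. Put
$$\Psi(m)=\int_K\min\big(\max(h_m,\tfrac14),\tfrac34\big).$$
For $m<m'$,
$$0\le\Psi(m')-\Psi(m)\le\int_S(h_{m'}-h_m)=m'-m.$$
By continuity in $m$, the function $\Psi$ is constant on every interval disjoint from $\mathcal I$. Finally, $\Psi(0)=\frac14A$, while
$$\Psi(1-\eta)\ge\tfrac34A-\int_S(1-h_{1-\eta})=\tfrac34A-\eta .$$
Therefore $|\mathcal I|\ge\frac12A-\eta$. Apply Lemma 7 on $\mathcal I$, and use $D_m\ge0$ elsewhere. ∎

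### 4.5 Conclusion

Integrate Lemma 6 over $m$ and apply Lemma 8:
$$c_0\rho^4\Big(\frac12\int_0^T\!\oint A_\rho(a_tk_\theta S)\,d\theta\,dt-\eta T\Big)\le\frac T\alpha+C_2 .$$
Divide by $T$ and let $T\to\infty$. Then let $\eta\to0$ and $\alpha\to N(S)$. This proves Theorem B with $C=2/c_0$. ∎

## 5. Invariant measures and lattices

*Proof of Corollary C.* By the Iwasawa decomposition, $a_tk_\theta=kp$ with $k$ a rotation and $p=p(t,\theta)\in P$. Thus $A_\rho(a_tk_\theta S_z)=A_\rho(S_{pz})$.

For $N\le\infty$, the set $Z_N=\{z:N(S_z)=N\}$ is $P$-invariant. So for every $T$,
$$\int_{Z_N}A_\rho(S_z)\,d\mu=\int_{Z_N}\frac1T\int_0^T\!\oint A_\rho(a_tk_\theta S_z)\,d\theta\,dt\,d\mu .$$
The integrands are bounded by one. By the reverse Fatou lemma and Theorem B, the left side is at most $C/(N\rho^4)$.

For $N=\infty$ it therefore vanishes for every $\rho$. Since $A_\rho(S_z)$ increases to $1$ as $\rho\to0$, we get $\mu(Z_\infty)=0$. ∎

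*Proof of Theorem A.* Scale $S$ to area one, and let $\Gamma\subset\Gamma(S)$ be a lattice. Apply Corollary C to $Z=G/\Gamma$ with $S_{g\Gamma}=gS$. Measurability follows from (1). ∎

**Remarks.** A surface containing an embedded disc of radius $2\rho$ has $A_\rho\ge\pi\rho^2$. By Corollary C, this event has probability $O(N^{-1}\rho^{-6})$. Integrating in $\rho$ gives the bound $O(N^{-1/6})$ stated in the introduction.

The dependence on $N$ in Theorem B and Corollary C is optimal. For odd $n\ge5$, the double regular $n$-gon has $N=n-2$, and its Veech group is the $(2,n,\infty)$ triangle group, of coarea less than $\pi$ [V3]. The unit ball about the orbifold point of order $n$ has area comparable to $1/n$. On this ball, $A_\rho$ is bounded below for a fixed small $\rho$, independently of $n$.

## 6. Proof of Theorem D

For $k\ge1$, let $O_k$ be the closed surface made of $4k$ squares of side $2^{-k}$, indexed by $\mathbb Z/4k$, as follows. Glue the right side of square $i$ to the left side of square $\sigma(i)$, and its top to the bottom of square $\tau(i)$, where
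$$\sigma=(0\ 1)(2\ 3)\cdots,\qquad\tau=(1\ 2)(3\ 4)\cdots(4k-1\ \ 0).$$

In coordinates that identify each square with $[0,1]^2$, define slits
$$s_k^-=[\tfrac14,\tfrac34]\times\{\tfrac12\}\ \text{ in square }0,\qquad s_k^+=[\tfrac14,\tfrac12]\times\{\tfrac12\}\ \text{ in square }2k.$$
The slits $s_k^+$ and $s_{k+1}^-$ have the same length. Cut along them and glue crosswise; call this *junction* $k$. Delete all square vertices and slit endpoints. The resulting surface $S$ has area $\sum4k\cdot4^{-k}<\infty$. It has infinite genus, because each $O_k$ has positive genus.

Let $v=(p,q)$ be a primitive integer vector with $q\neq0$ and $L=|p|+|q|$ odd. Such directions are dense. We show that each of them is fixed by a parabolic element of $\Gamma(S)$.

A word of odd length in the involutions $\sigma,\tau$ is an involution. So on $O_k$, a trajectory in direction $v$ is either a closed curve or a saddle connection, and it crosses at most $2L$ sides. Each crossing changes the index of the square by $\pm1$. Thus for $k\ge L$, no such trajectory meets both $s_k^-$ and $s_k^+$.

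Every trajectory of $S$ in direction $v$ is therefore of one of three kinds:

- it lies in $O_1\cup\dots\cup O_L$ and misses junction $L$;
- it meets a junction $k\ge L$, meets no other junction, and stays in at most $8L+2$ squares of $O_k\cup O_{k+1}$;
- it meets no junction, and stays in at most $2L$ squares of one $O_k$.

In each case there is an $n$ such that the trajectory lies in $O_1\cup\dots\cup O_n$, misses $s_n^+$, and stays in a union of squares of area at most $\kappa4^{-n}$. Here $\kappa$ is an integer depending only on $v$.

Let $S_n$ be the finite-type surface obtained by gluing only $O_1,\dots,O_n$, with the same points deleted. It is tiled by squares of side $\delta=2^{-n-2}$, and the deleted points are vertices of this tiling. Trajectories meeting $O_k$ are trajectories of $S_{\max(L,k+1)}$. Hence $S$ decomposes into a locally finite family of cylinders and saddle connections in direction $v$.

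Take one of these cylinders, with $n$ chosen as above for its core curve. It is a cylinder of $S_n$. So its height is $i\delta/|v|$ and its core curve has holonomy $j\delta v$, for positive integers $i$ and $j$. The core curve covers a closed geodesic of $\mathbb R^2/\delta\mathbb Z^2$ with degree $j$, so it meets at least $j$ tiles. Therefore $j\le16\kappa$.

Put $M=(16\kappa)!$. The shear $w\mapsto w+M\det(v,w)\,v$ moves one boundary of the cylinder relative to the other by $Mi\delta v$, which is a multiple of $j\delta v$. It thus acts on every cylinder as a power of a Dehn twist. These twists glue to an affine automorphism of $S$, as required.

It remains to show that $\Gamma(S)$ is discrete. It contains parabolics with different fixed directions, so it is Zariski dense. The Lie algebra of its closure is therefore an ideal, and $\Gamma(S)$ is either discrete or dense in $G$.

If it were dense, every $gS$ would be isomorphic to some $g'S$ with $\|g'\|\le2$. By (1) we would have $A_\rho(gS)\ge A_{2\rho}(S)>0$ for all $g$ and a fixed small $\rho$. After scaling $S$ to area one, this contradicts Theorem B.

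So $\Gamma(S)$ is discrete and its parabolic fixed points are dense in the circle. It is of the first kind. ∎

## 7. Proof of Theorem E

### 7.1 Prescribing the parity of crossings

Let $B\subset\mathbb R^2$ be an open disc, and let $\mathcal L(B)$ be the space of lines meeting $B$. Give it the measure $|\cdot|$ defined by $d\theta\,dp$, where $\theta\in\mathbb R/\pi\mathbb Z$ is the direction and $p$ is the transverse coordinate.

For a finite family $\Sigma$ of closed segments in $B$, let $U(\Sigma)$ be the set of lines meeting at least one of them. Let $\mathrm{Odd}(\Sigma)$ be the set of lines meeting an odd number of them.

The first part of the next lemma is a form of the Venetian blind construction [Da, Fa].

**Lemma 9.** *Every measurable set $A\subset\mathcal L(B)$ can be approximated arbitrarily well in measure (i) by sets $U(\Sigma)$, and (ii) by sets $\mathrm{Odd}(\Sigma)$.*

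*Proof.* (i) Let $\sigma\subset B$ be a segment of direction $\alpha_0$, and let $\alpha_0<\beta<\alpha_0+\pi$. Let $\mathcal R$ be the set of lines that meet $\sigma$ and have direction in $[\alpha_0,\beta]$.

Every line has arbitrarily small neighbourhoods of this form. The approximable sets are closed under finite unions and under limits in measure. So it suffices to approximate $\mathcal R$.

Fix a small $\eta>0$. Take equally spaced angles
$$\alpha_0>\alpha_1>\dots>\alpha_n=\beta-\pi+\eta$$
with step $\gamma$. Put $\Sigma_0=\{\sigma\}$. Given a family $\Sigma_k$ of direction $\alpha_k$, cut its segments into short pieces. Write
$$e^{i\alpha_k}=p_ke^{i\alpha_{k+1}}+q_ke^{i\beta},\qquad p_k,q_k>0 .$$
Replace each piece $[z,z+\ell e^{i\alpha_k}]$ by $[z,z+\ell p_ke^{i\alpha_{k+1}}]$, and call the new family $\Sigma_{k+1}$. The construction has three properties.

First, for $\varphi\in[\alpha_0,\beta]$ we have $p_k\sin(\varphi-\alpha_{k+1})\ge\sin(\varphi-\alpha_k)\ge0$. So the projection of $\Sigma_{k+1}$ along the direction $\varphi$ contains that of $\Sigma_k$.

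Second, the total length of $\Sigma_k$ times $\sin(\beta-\alpha_k)$ is independent of $k$. So these lengths are bounded by a number $\Lambda$ that depends on $\eta$ but not on $\gamma$.

Third, by taking the pieces short enough at each step, we can keep all later families in $B$ and in an arbitrarily small neighbourhood of $\Sigma_k$. We choose this neighbourhood so that each of its projections exceeds that of $\Sigma_k$ in length by at most $\gamma$.

Now consider the projection of $\Sigma_n$ along $\varphi$. For $\varphi\in[\alpha_0,\beta]$, it contains the projection of $\sigma$ and exceeds it in length by at most $\gamma$. For $\varphi\in[\alpha_{k+1},\alpha_k]$, comparison with $\Sigma_k$ shows that it has length at most $(\Lambda+1)\gamma$. The remaining directions have measure $\eta$. Hence
$$|U(\Sigma_n)\,\triangle\,\mathcal R|\le\pi(\Lambda+1)\gamma+\eta\operatorname{diam}B.$$
Choose first $\eta$ and then $\gamma$ small.

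(ii) Suppose $|A|>0$. By (i), choose $\Sigma$ with $|U(\Sigma)\triangle A|\le|A|/4$. Let $\Sigma'$ be a uniformly random subfamily of $\Sigma$. Each line of $U(\Sigma)$ belongs to $\mathrm{Odd}(\Sigma')$ with probability $\frac12$. So for some $\Sigma'$,
$$|A\triangle\mathrm{Odd}(\Sigma')|\le\tfrac34|A|.$$
Repeat the argument with $A\triangle\mathrm{Odd}(\Sigma')$ in place of $A$. The sets $\mathrm{Odd}(\Sigma)$ are closed under symmetric difference, so this proves (ii). ∎

### 7.2 Cocycles over the torus

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. On $Y=\mathbb T\times[0,\pi)$ consider the flow $\varphi_t(x,\theta)=(x+te^{i\theta},\theta)$. We ignore directions of rational slope. Choose embedded discs $B_1,B_2,\ldots$ in $\mathbb T\setminus\{0\}$ that have disjoint closures and converge to $0$. Regard $\mathcal L(B_n)$ as the set of chords of $B_n$.

We use three kinds of $\mathbb Z/2$-valued cocycles $c(y,t)$. Identities between them are meant for each $t>0$ and almost every $y$.

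- For a finite family of segments $\Sigma$, let $c_\Sigma(y,t)$ count the crossings of these segments during the time interval $(0,t]$.
- For $A\subset\mathcal L(B_n)$, let $c_A(y,t)$ count the times in $(0,t]$ at which the trajectory, running along a chord in $A$, passes its midpoint. Note that $c_A+c_{A'}=c_{A\triangle A'}$.
- For measurable $\psi:Y\to\mathbb Z/2$, let $\delta\psi(y,t)=\psi(\varphi_ty)-\psi(y)$.

We need two observations.

**(a)** *If $\Sigma$ lies in $B_n$, then $c_\Sigma=c_{\mathrm{Odd}(\Sigma)}+\delta\psi$ with $\psi$ supported in $B_n\times[0,\pi)$.*

Indeed, let $\psi$ be the value of $c_\Sigma+c_{\mathrm{Odd}(\Sigma)}$ accumulated since the trajectory entered $B_n$. This value is zero when the trajectory leaves $B_n$.

**(b)** *Let $c$ be a cocycle counting locally finitely many events along trajectories. For each $n$, we have $c=c_{A'}+\delta\psi$ for some $A'\subset\mathcal L(B_n)$ and some $\psi$. If $c=c_A$ with $A\subset\mathcal L(B_{n-1})$, then for fixed $n$ the measure of $\{\psi\neq0\}$ tends to $0$ with $|A|$.*

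Indeed, every trajectory passes midpoints of chords of $B_n$ at a discrete set of times with bounded gaps. Let $\psi$ be the count accumulated since the last such passage. Let $A'$ consist of the chords for which the count since the previous passage is odd. This gives the identity.

For the last assertion, fix $\epsilon>0$. There is an $M$ bounding the gaps for all directions outside a set of measure $\epsilon$. Then $\{\psi\ne0\}$ has measure at most $\epsilon+M|A|$.

### 7.3 The construction

Let $b(y,t)$ count the crossings of the circle $\{x_1=\frac12\}$ if $\theta\in\mathcal E$, and put $b=0$ if $\theta\notin\mathcal E$. By (b), we have $b=c_{A_1}+\delta\psi_0$ for some $A_1\subset\mathcal L(B_1)$.

Given $A_n\subset\mathcal L(B_n)$, use Lemma 9 to choose a family $\Sigma_n$ in $B_n$ with $|A_n\triangle\mathrm{Odd}(\Sigma_n)|$ very small. By adding one tiny segment, we may assume that some point is an endpoint of exactly one segment of $\Sigma_n$.

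Apply (a) to $\Sigma_n$. Apply (b) to the cocycle of $A_n\triangle\mathrm{Odd}(\Sigma_n)$ and the disc $B_{n+1}$. If the approximation was good enough, we obtain $A_{n+1}\subset\mathcal L(B_{n+1})$ and $\psi_n$ with
$$c_{A_n}=c_{\Sigma_n}+c_{A_{n+1}}+\delta\psi_n,\qquad\mathrm{Leb}\{\psi_n\ne0\}\le2^{-n}+\pi\,\mathrm{area}(B_n).$$

These measures are summable. By the Borel–Cantelli lemma, $\psi=\sum_{n\ge0}\psi_n$ is almost everywhere a finite sum. Almost every trajectory segment of length $t$ misses $0$, so it meets only finitely many of the discs $B_n$. Summing the identities above therefore gives
$$b=\sum_{n\ge1}c_{\Sigma_n}+\delta\psi. \tag{8}$$

Let $Z\subset\mathbb T$ consist of $0$ and the endpoints of all the segments. Its only accumulation point is $0$. Let $S$ be the double cover of $\mathbb T\setminus Z$ whose sheets are exchanged each time a segment is crossed. It is branched at some point of every $B_n$, so it is connected and has infinite genus.

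Up to null sets, the flow on $S$ in direction $\theta$ is the skew product on $\mathbb T\times\mathbb Z/2$ with cocycle $\sum c_{\Sigma_n}$. By (8) and Fubini's theorem, for almost every $\theta$ the map
$$(x,i)\mapsto(x,i+\psi(x,\theta))$$
conjugates it to the skew product with cocycle $b$. This holds first for rational times, and then for all times by continuity of the flows on $L^2$.

For $\theta\notin\mathcal E$, the skew product with cocycle $b$ consists of two disjoint copies of the torus flow, so it is not ergodic. For $\theta\in\mathcal E$, it is an irrational linear flow on $\mathbb R^2/(2\mathbb Z\times\mathbb Z)$, so it is ergodic. ∎
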